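\documentclass{article}

\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]

\newenvironment{proof}{\noindent\emph{Proof.\,}}{\hfill$\square$\medskip}
\DeclareMathOperator{\occ}{occ}
\DeclareMathOperator{\suf}{suf}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\anc}{anc}
\DeclareMathOperator{\lft}{left}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Sel}{Sel}
\newcommand{\tO}{\widetilde O}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}

\title{Transforming Men into Mice with Repeats: A Sublogarithmic Approximation for Rearrangement Distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

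\maketitle

\begin{abstract}
When two chromosomes contain repeated genes, a short rearrangement scenario must decide which copy corresponds to which. Up to constant factors, this is the minimum common string partition problem (\emph{MCSP}). The best approximation ratio known for it has been logarithmic since the work of Cormode and Muthukrishnan in 2002. We obtain the first sublogarithmic ratio. Our results are as follows, where the input is a pair of strings of length $n$.
\begin{enumerate}
\item We give a randomized polynomial time algorithm for MCSP with ratio $(\log n)^{3/4}(\log\log n)^{O(1)}$. The strings may be signed or unsigned, and neither the alphabet nor the duplication number is restricted.
\item The same ratio follows for the reversal, transposition and block-interchange distances of strings, and for the edit distance with moves.
\item The analysis rests on a structure theorem for a linear relaxation of MCSP. In the difference of two solutions, apart from a small total error, every substring is straddled by one positive and one negative group of cuts. This turns rounding into a system of two-variable equations over bits.
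\end{enumerate}
\end{abstract}

\section{Introduction}

Rearrangement distances are well understood when each gene occurs once. Hannenhalli and Pevzner showed how to sort a signed permutation by the fewest reversals in polynomial time~\cite{HP}. For unsigned permutations the problem is NP-hard~\cite{Caprara}, but it has a $1.375$-approximation~\cite{BHK}.

Real chromosomes contain repeats. Tong \emph{et al.}~\cite{Tong} studied symmetric reversals, which must be flanked by inverted repeats. They gave an algorithm for the decision problem, proved the optimization problem NP-hard, and asked for approximation algorithms. Their treatment starts from a bijection between the equal adjacencies of the two chromosomes, which is essentially unique when the duplication number is 2. With more copies, an optimization algorithm has to choose such a correspondence. This difficulty is common to all the standard rearrangement models, and it is isolated in the \emph{minimum common string partition} problem (MCSP)~\cite{Chen,GKZ}.

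MCSP is APX-hard already for duplication number 2~\cite{GKZ}. For duplication number $d$, Kolman and Wale\'n gave an $O(d)$-approximation~\cite{KW}. The problem is fixed-parameter tractable in the number of blocks~\cite{BK}, and integer programs for it have been studied experimentally~\cite{BR}. On general strings the greedy algorithm has ratio $\Omega(n^{0.43})$~\cite{CKS}. The standard guarantee is the ratio $O(\log n\log^* n)$ of Cormode and Muthukrishnan~\cite{CM}, proved for the closely related edit distance with moves~\cite{SS}. Randomized parsing removes the factor $\log^*n$. The factor $\log n$ is inherent in their method, which treats each of the $\log n$ length scales separately and may pay for one optimal cut at every scale. To our knowledge, no ratio $o(\log n)$ was known.

In this paper we obtain the ratio $(\log n)^{3/4}(\log\log n)^{O(1)}$. We solve a linear program that sees all scales at once, and compare its solution with an optimal integer one. Their difference defines a flow among the extensions of each substring. After short cycles are removed, the flow through a word essentially cannot grow when the word is extended. It is therefore almost constant at most scales, and this forces the relevant equations to have just two significant terms. Such equations can be rounded by the algorithm of Goemans and Williamson~\cite{GW}. Our theorem concerns unrestricted operations; it does not handle the additional flanking condition of~\cite{Tong}.

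Several ideas come from earlier work. The linear program is an analogue of Calegari's program for stable commutator length~\cite{Calegari}; Heuer~\cite{Heuer} related commutator length to block interchanges. The structure theorem was suggested by the role of surfaces in Rips' theory of systems of isometries~\cite{BF,GLP}, and by half-integrality in measurable matchings~\cite{BKS}, though we use no result from these papers. Section 3 follows the plan of~\cite{CM}, using random minimizers~\cite{SWA} and, as in~\cite{KK}, a separate rule for periodic regions. The random order and random radius of Section 4 are those of C\u{a}linescu, Karloff and Rabani~\cite{CKR}.

Section 2 contains the definitions. Section 3 gives a logarithmic algorithm, which later repairs our rounding errors. Section 4 reduces MCSP to a linear system, and Section 5 proves the structure theorem. Section 6 presents the algorithm and its applications, and Section 7 concludes.

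\section{Preliminaries}

A \emph{chromosome} is a string of signed genes. The \emph{mirror image} $\bar w$ of a string $w$ is its reversed and negated form. A \emph{palindrome} is a string with $w=\bar w$; it has the form $v\bar v$. Two chromosomes are \emph{related} if every gene occurs equally often in both, counting both orientations.

\begin{definition}{Minimum Common String Partition, \textbf{MCSP} for short.}

\textbf{Instance:} Two related chromosomes $A$ and $B$ of length $n$.

\textbf{Task:} Cut $A$ and $B$ into as few blocks as possible, so that some bijection sends each block $w$ of $A$ to a block of $B$ equal to $w$ or $\bar w$.
\end{definition}

The unsigned problem is the case where all signs are positive. We replace $A,B$ by $XAX',XBX'$, where $X$ and $X'$ each consist of $n$ new distinct genes. This increases the optimum by at most 2, and a common partition of the new strings restricts to one of the old strings. From now on $A,B$ are the new strings, and $k$ is their optimum. Put
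\[
T=\lceil\log_2 3n\rceil,\qquad g=\lceil10\log_2T\rceil,\qquad \eta=2^{-g}\le T^{-10}.
\]
The notation $\tO$ hides powers of $g$. We may assume that $n$ exceeds any given constant. \emph{Level} $t$ refers to the length $2^t$.

A \emph{chain} is a finite linear combination of symbols $[w]$, where $w$ is a nonempty string. A \emph{cut} is a pair $\lambda=(L,R)$ of nonempty strings. Its mirror image is $(\bar R,\bar L)$, and its \emph{boundary} is
\[
\partial\lambda=[LR]-[L]-[R].
\]
Maps on strings or cuts are extended linearly, and $\|\cdot\|$ always denotes the $\ell_1$ norm. A combination is \emph{symmetric} if it equals its mirror image. A \emph{solution} for a chain $z$ is a symmetric integer combination $y$ of cuts with $\partial y=z$. Let $z_0=[A]+[\bar A]-[B]-[\bar B]$.

\begin{lemma}\label{equiv}
(I) The chain $z_0$ has a solution $y^*$ with $\|y^*\|\le4k$, in which every $LR$ is a substring of $A,\bar A,B$ or $\bar B$.
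(II) From any solution $y$ for $z_0$ we can compute a common partition with at most $2\|y\|+1$ blocks, in time polynomial in $\|y\|$ and the string lengths.
\end{lemma}

\begin{proof}
(I) Cut the optimal blocks off $A$ one at a time, do the same for $B$ with negative coefficients, and add the mirror images.

(II) Identify each string with its mirror image. Apply to $\partial y=z_0$ the linear map that sends $[w]+[\bar w]$ to $[w]$ for $w\ne\bar w$, and $[v\bar v]$ to $[v]$. For a palindrome $w=v\bar v$ it sends $[w]+[\bar w]$ to $2[v]=[w]-\partial(v,\bar v)$. We thus get an integer combination $y'$ with $\|y'\|\le2\|y\|$ and $\partial y'=[A]-[B]$ under the identification.

Write $y'$ as a sum of terms $\pm(L,R)$. Let the list $\mathcal U$ contain $A$, the strings $L,R$ of each positive term, and $LR$ for each negative term. Let $\mathcal V$ contain $B$, the string $LR$ of each positive term, and $L,R$ for each negative term. The lists agree up to order and mirror images, which gives a bijection $f$ from the letters of $\mathcal U$ to those of $\mathcal V$. Identifying the two copies of each letter within a term gives a bijection $f'$ from the letters of $\mathcal V\setminus B$ to those of $\mathcal U\setminus A$.

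Starting from each letter of $A$, apply $f$ and $f'$ alternately. By injectivity these walks are disjoint and end in $B$. Two adjacent letters of $A$ travel together, keeping their relative orientation, unless $f'$ separates them at the cut of a positive term. Each such cut separates at most one pair. Cutting $A$ at the separated pairs gives the partition.
\end{proof}

For a string $w$, let $\occ_\ell[w]$ be the vector counting its substrings of length $\ell$, with coordinates $\occ_u[w]$. Let $\suf_\ell[w]$ be the indicator vector of its suffix of length $\ell$, or zero if $|w|<\ell$. The \emph{discrepancy} of a chain is
\[
\disc_\ell(z)=\|\occ_\ell z\|/\ell+\|\suf_\ell z\|.
\]
The vector $\occ_\ell\partial\lambda$ counts the substrings straddling the cut, so its norm is at most $\min(\ell,|L|,|R|)$. If $|R|\ge\ell$, then $\suf_\ell\partial\lambda=-\suf_\ell[L]$. Always $\disc_\ell(\partial\lambda)\le4$.

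Besides linear programming, we use two known results. The first is the theorem of Fine and Wilf~\cite{FW}: a string of length at least $p+q$ with periods $p$ and $q$ has period $\gcd(p,q)$. The second is the following.

\begin{theorem}[Goemans and Williamson~\cite{GW}]\label{gw}
Consider constraints $\xi_i=\xi_j$ and $\xi_i\ne\xi_j$ on bits, with nonnegative weights of total $W$. If some assignment violates weight at most $V$, then a randomized polynomial time algorithm finds one violating expected weight $O(\sqrt{VW}+1)$.
\end{theorem}

Constraints on a single bit are also allowed, by adding a reference bit.

\section{An $O(\log n)$-Approximation from Substring Counts}

We first bound the cost of a chain by the sum of its discrepancies.

Fix a set $\mathcal R$ that contains exactly one rotation of every primitive string and is closed under mirror images. This is possible: if $\bar v$ is a rotation of $v$, then $v$ is a product of two palindromes, and rotating to the middle of one of them gives a palindrome. The choices can be made lexicographically.

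Let $\ell=2^t$. A position between two letters of a string is \emph{valid} if it has at least $2\ell$ letters on each side. These $4\ell$ letters form its \emph{window}. The position is \emph{periodic} if its window is the central part of $\cdots vv|vv\cdots$ for some $v\in\mathcal R$ with $|v|\le\ell$. Order the pairs $\{U,\bar U\}$ of windows at random. Mark all periodic positions. In each interval of $\ell$ consecutive valid nonperiodic positions, also mark the positions whose window comes first. The marks cut $w$ into \emph{pieces of level $t$}, of length at most $5\ell$. Let $\delta_t[w]$ be their sum. The pieces of level $-1$ are the letters, and for this level we put $\ell=1$.

A \emph{pattern of level $t$} is a piece of level $t$ or $t+1$ together with the marks of the other level inside it, provided there is at least one. These marks factor the piece. Merge each maximal sequence of equal consecutive factors from $\mathcal R$ into one power. The \emph{cost} of the pattern is the resulting number of factors.

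\begin{lemma}\label{pattern}
The patterns of level $t$ starting in any $\ell$ consecutive letters of a string have expected total cost $O(1)$.
\end{lemma}

\begin{proof}
The case $t=-1$ is clear. Otherwise consider a stretch of length $O(\ell)$.

If two periodic positions are at distance at most $2\ell$, their windows share at least $2\ell$ letters. By the theorem of Fine and Wilf they have the same $v$, and all pieces between them equal $v$. So the periodic marks form $O(1)$ such progressions.

In an interval of $\ell$ valid nonperiodic positions the windows are distinct, since two equal windows would have a periodic position between them. Hence at most two positions come first, and a given position does so with probability at most $2/\ell$. When the interval slides by one, a new mark appears only if the entering or the leaving position comes first. There are $O(1)$ maximal ranges in which the interval can slide. So the expected number of nonperiodic marks is $O(1)$.

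The same statements hold at level $t+1$. A progression of level $t+1$ with $|v|>\ell$ has $O(1)$ marks in the stretch. One with $|v|\le\ell$ consists of pieces of level $t$ and contains no pattern. Thus there are $O(1)$ patterns in expectation, and their marks consist of $O(1)$ progressions and an expected $O(1)$ further marks.
\end{proof}

\begin{theorem}\label{repair}
Let $z$ be a symmetric integer chain with $\occ_1z=0$. In randomized time polynomial in $\|z\|$ and the string lengths, we can find a solution $y$ for $z$ with
\[
\E\|y\|=O\Bigl(\|z\|+\sum_{t\ge0}\disc_{2^t}(z)\Bigr).
\]
\end{theorem}

\begin{proof}
We first work modulo the relations $[v^j]=j[v]$ for $v\in\mathcal R$. We have $\delta_{-1}z=0$, and $\delta_tz=z$ for large $t$. Let $n_P(z)$ be the signed number of occurrences of a pattern $P$ in $z$. Passing through the common refinement of the two levels gives
\[
\delta_{t+1}z-\delta_tz=\sum_P\pm n_P(z)\bigl([P]-\text{sum of the factors of }P\bigr).
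\]
Each bracket is the boundary of $O(\mathrm{cost}(P))$ cuts. For mirror patterns we use mirror cuts. If $P$ is its own mirror image, we cut it at the center, treat the halves symmetrically, and rejoin the central factor if there is one. The resulting combination is symmetric.

It remains to bound $\sum_P|n_P(z)|\,\mathrm{cost}(P)$. For $t\ge0$, strings shorter than $4\ell$ have no patterns. So, by Lemma~\ref{pattern}, strings shorter than $64\ell$ contribute an expected $O(\|z\|)$ over all levels. Pad the other strings with blanks. A pattern is determined by any padded window of length $64\ell$ in whose middle $\ell$ letters it starts, and there are $\ell$ such windows. The signed counts of the padded windows that meet the strings have norm at most $128\ell\disc_{64\ell}(z)$, because prefixes are mirror images of suffixes. By Lemma~\ref{pattern} the expected contribution is $O(\disc_{64\ell}(z))$.

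We now have a symmetric $y$ of the required norm such that $z-\partial y$ is a sum, over $v\in\mathcal R$, of chains $\sum_jc_j[v^j]$ with $\sum_jjc_j=0$. Its norm is at most $\|z\|+3\|y\|$. If $v\ne\bar v$, join the positive terms into one power and the negative terms into another. These cancel, and we have used at most $\sum|c_j|$ cuts. Use the mirror cuts for $\bar v$. If $v=\bar v$, first cut each $v^j$ symmetrically into $v^{\lfloor j/2\rfloor},v^{j\bmod2},v^{\lfloor j/2\rfloor}$. All coefficients become even, that of $[v]$ because $\sum jc_j=0$. Solve half of this chain as before and add the mirror cuts.
\end{proof}

Since $\disc_\ell(z_0)\le4\|y^*\|$, this already gives the ratio $O(\log n)$. To do better, we will first choose cuts that remove most of the discrepancy at all levels simultaneously.

\section{A Linear System for MCSP}

Let $x$ minimize $\|x\|$ among the symmetric \emph{real} combinations with $\partial x=z_0$ that use the $O(n^3)$ cuts allowed in Lemma~\ref{equiv}(I). Then $\|x\|\le4k$. The weight of $x$ may be spread over nearby cuts with similar contexts, so we group such cuts before rounding.

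We view a cut as the infinite word $\cdots\#\#L|R\#\#\cdots$ with a marked position, where the blank $\#$ is its own mirror image. For $H\ge10\rho$, define a random map $\Sel(H,\rho)$ as follows. Order the pairs $\{U,\bar U\}$ of words of length $2H$ at random, except that palindromes come first. Choose $\rho'$ uniformly from $\{\rho+1,\dots,2\rho\}$. The map returns the first window of length $2H$ whose center is within distance $\rho'$ of the mark. We always have $\rho\le2^T$.

\begin{lemma}\label{select}
The map $\Sel(H,\rho)$ is well defined and commutes with mirror images. Suppose that two words, aligned with their marks at distance $\delta\le\rho$, agree within distance $H+3\rho$ of the first mark. Then their images differ with probability $O(T\delta/\rho)$.
\end{lemma}

\begin{proof}
Suppose that $U\ne\bar U$ are both centered within $3\rho$ of the mark. They overlap, and their union is its own mirror image. Its center cannot be a gene. It cannot be a blank either, as the genes are contiguous and $U$ contains one. So the window midway between them is a palindrome, and it precedes both. Hence in each range the first pair is represented by a single word.

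As the radius about the first mark grows to $3\rho$, the first window changes $O(\log\rho)$ times in expectation, by the usual count of records in a random order. If it does not change between the radii $\rho'-\delta$ and $\rho'+\delta$, the two images agree.
\end{proof}

Arrange the levels $10g^2,\dots,T$ as the leaves of a balanced binary tree. A node is an interval $I=[s,t]$ of levels. If its height is $h$, put
\[
r_I=2^s\eta^{h+2},\qquad m_I=2^{t+2h+2},\qquad
I^+=\bigl[\log_2(\eta^2r_I),\ \log_2(4m_I/\eta)\bigr].
\]
We write $r,m$ when $I$ is clear. If $J$ is the parent of $I$, then $r_J\le\eta r_I$ and $m_J\ge4m_I$. We have $I^+\subseteq[2g,2T]$. Since $I^+$ extends $I$ by $O(g^2)$ levels, each level belongs to $O(g^2)$ of the sets $I^+$.

For each node choose an independent copy of $\Sel(4m,\eta r)$. Its value on a cut is the \emph{padded cell} of that cut, and we regard it as a cut at its midpoint. A \emph{cell} is a padded cell without blanks. Let $\cell_I(\lambda)$ be the padded cell of $\lambda$ if it is a cell, and zero otherwise.

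A \emph{placement} of a marked word on a word $u$ is an \emph{index} $i\in\{1,\dots,|u|\}$ such that $u$ is the window with $i$ letters before the mark and $|u|-i$ after it.

For each node $I$ we have a variable $Y_I(\omega)$ for every cell $\omega$, where $\omega$ and $\bar\omega$ share one variable. We also have a variable $Y_I(p,w)$ whenever $|w|=r$ and $|p|\in\{m,m+r,\dots,2m-r\}$. All words here are substrings of $A,\bar A,B,\bar B$. The equations and their weights are:
\begin{align}
\sum_{(\omega,i)\text{ on }u}Y_I(\omega)&=\occ_uz_0
&&\text{for }I=\{t\},\ |u|=2^t;\ \text{weight }2^{-t},\tag{E1}\\
\sum_{\cell_I(\omega')=\omega}Y_J(\omega')&=Y_I(\omega)
&&\text{for }J\text{ the parent of }I;\ \text{weight }1,\tag{E2}\\
\sum_{(\omega,i)\text{ on }pw,\ i>|p|}Y_I(\omega)&=Y_I(p,w)
&&\text{weight }1/m,\tag{E3}\\
\sum_wY_I(p,w)&=0
&&\text{weight }1/m.\tag{E4}
\end{align}
Equation (E1) fixes the substring counts, (E2) asks that the same cuts serve many levels, and (E3) and (E4) fix the suffix counts. The \emph{violation} $\viol(Y)$ is the weighted sum of the absolute errors.

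Define an assignment $D$ by $D_I=\cell_I(x)$ on cells, and by (E3) on the other variables. Define the integer assignment $D^*$ from $y^*$ in the same way. Each node contributes $O(k)$ to the following sum:
\begin{equation}\label{mass}
\sum_{\text{equations}}\text{weight}\cdot\sum_{\text{terms}}|\text{value under }D|=O(kT).
\end{equation}
Here and below, a \emph{term} is one occurrence of a variable, with coefficient $\pm1$.

\begin{theorem}\label{realize}
Given an integer assignment $Y$ with $|Y|\le5|D|$ in every coordinate, we can find in randomized polynomial time a solution for $z_0$ of expected norm $O(\viol(Y))+\tO(k)$.
\end{theorem}

\begin{proof}
Regard $Y_I$ as a symmetric combination of cuts, of norm $O(k)$. Put $C_I=Y_I-\cell_I(Y_J)$, where $J$ is the parent of $I$; at the root, quantities indexed by $J$ are zero. By (E2), $\sum_I\|C_I\|\le\viol(Y)+O(k)$.

\emph{Aligning the suffixes.} Put $\lft(L,R)=[L]$. For $|p|\ge m$, let $\anc_I(p)$ be the result of a fresh copy of $\Sel(m/4,r/\eta)$, applied at the position $m/4+4r/\eta$ letters before the end of $p$. Then $p=p'v$, where $p'$ ends with $\anc_I(p)$ and $0<|v|\le6r/\eta$. Define chains
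\[
e_I=\anc_I\bigl(e_J+\lft C_I\bigr).
\]
Let $f_I$ be obtained from $e_J+\lft C_I$ by replacing each $[p]$ by the cut $(p',v)$. For $\ell=2^j$ with $j\in I$, we have $\suf_\ell\partial\bar f_I=0$, and hence
\begin{equation}\label{ends}
\suf_\ell\partial(C_I+f_I+\bar f_I)=\suf_\ell(e_J-e_I).
\end{equation}

The maps $\anc_J$ and $\cell_I$ move the end of a left side by $O(r_I)$ letters. By Lemma~\ref{select} this changes its image under $\anc_I$ with probability $O(\eta T)$. Induction down the tree gives
\[
\E\|e_I-\anc_I\lft Y_I\|=O(g\eta Tk).
\]
A cell $(L,R)$ has exactly $m$ placements in the equations (E3). In each of them $p$ is a substring of $L$ ending within $r$ letters of its end, so $\anc_I(p)=\anc_I(L)$ with probability $1-O(\eta T)$. Up to an expected error $O(\eta Tk)$, therefore,
\[
\anc_I\lft Y_I=\frac1m\sum_p\Bigl(\sum_w\ \sum_{(\omega,i)\text{ on }pw,\ i>|p|}Y_I(\omega)\Bigr)[\anc_I(p)].
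\]
The norm of the right side is at most the violation of (E3) and (E4) at $I$. Thus $\sum\|e_I\|$ and $\sum\|f_I\|$ have expectation $O(\viol(Y)+k)$.

\emph{Restricting cuts to their levels.} Let $\lambda|_\ell$ keep at most $\ell$ letters on each side of the mark. Its boundary has the same substring and suffix counts as $\partial\lambda$ at lengths up to $\ell$, and zero counts at lengths above $2\ell$. For $I=[s,t]$ put $\lambda^I=\lambda|_{2^t}-\lambda|_{2^{s-1}}$. Except at the two levels $s$ and $t+1$, this has the counts of $\lambda$ at levels in $I$, and zero counts elsewhere. Let
\[
y=\sum_I(C_I+f_I+\bar f_I)^I,\qquad z=z_0-\partial y .
\]
Then $\E\|y\|=O(\viol(Y)+k)$. The two exceptional levels of each node add at most this order to $\E\sum_t\disc_{2^t}(z)$, and we ignore them from now on.

A level below $10g^2$ contributes $O(k)$. At a level $t$ of the tree, only the nodes containing $t$ contribute. Replacing $Y_J$ by $\cell_I(Y_J)$ changes $O(\eta2^t)$ substrings per unit of weight, and each cut of $f_I$ straddles $O(\eta2^t)$ substrings. As $\|f_I\|=O(gk)$, the sum of the $C_I$ telescopes and shows that $2^{-t}\|\occ_{2^t}z\|$ is at most the violation of (E1) at level $t$ plus $\tO(\eta k)$. By~\eqref{ends}, $\suf_{2^t}z=\suf_{2^t}(z_0+e_{\{t\}})$. Finally $\suf_\ell z_0=0$ for $\ell\le n$, because of the strings $X,X'$.

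So $\E\sum_t\disc_{2^t}(z)=O(\viol(Y))+\tO(k)$. Add to $y$ the solution for $z$ given by Theorem~\ref{repair}.
\end{proof}

\section{The Structure of the Difference of Two Solutions}

Put $\Delta=D-D^*$. We show that under $\Delta$ the equations are close to having one positive and one negative term. The constructions of this section are used only in the analysis.

Let $\psi(\xi)=\xi/(1+\xi)$. For a list $v$ of reals whose positive entries sum to $P$ and whose negative entries sum to $-P'$, define its \emph{defect} by
\[
\df(v)=\sum_i\psi(|v_i|)-\psi(P)-\psi(P').
\]
For nonnegative entries with sum $P$ this equals
\begin{equation}\label{defformula}
\sum_i\frac{v_i(P-v_i)}{(1+v_i)(1+P)}.
\end{equation}
The defect of an equation is the defect of the list of its terms under $\Delta$, after all terms are moved to one side. To \emph{close} a list is to append minus its sum.

\begin{lemma}\label{defect}
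(I) The defect is nonnegative and $1$-Lipschitz. It does not increase when an entry moves towards zero, or when two entries are replaced by their sum.
(II) If disjoint sublists of $v$ are closed, their defects sum to at most $3(\df(v)+|\sum_iv_i|)$.
\end{lemma}

\begin{proof}
Part (I) holds because $\psi$ is concave, $\psi(0)=0$ and $0\le\psi'\le1$.

For (II), close $v$ and put the unused entries in one more sublist. So we may assume that $P=P'$ and that the sublists partition $v$. Let sublist $j$ have positive and negative totals $P_j,P'_j$. Then $\df(v)$ is the sum of the defects of the sublists and of the two lists $(P_j)_j$ and $(P'_j)_j$. If $P_j\le P'_j$, closing sublist $j$ adds $\df(P_j,P'_j-P_j)\le\df(P_j,P-P_j)$. When $P_j\le P/2$, this is at most twice the $j$th summand of~\eqref{defformula} for $(P_j)_j$. For the at most one larger $P_j$, it is at most $\df((P_j)_j)$ by (I). The case $P_j>P'_j$ is symmetric.
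\end{proof}

\noindent\textbf{Atoms.}
Let $N$ be a large common denominator of the coefficients of $x$. For each summand $\gamma(L,R)$ of $x$, and each of $-y^*$, create $N|\gamma|$ quadruples of \emph{atoms}. A quadruple consists of $(L,R)$ and $(\varepsilon,\varepsilon)$ with the sign of $\gamma$, and $(L,\varepsilon)$ and $(\varepsilon,R)$ with the opposite sign. Each atom has mass $1/N$, so the total mass is $O(k)$. A quadruple splits into two \emph{$L$-pairs}, whose atoms have equal left sides and opposite signs. It likewise splits into two \emph{$R$-pairs}.

Atoms are padded with blanks, and words may now contain blanks. An atom is \emph{void} if both sides are empty. A word is \emph{blank} if all its letters are blanks. A family of atoms is \emph{balanced up to $\ell$} if, for each $u$ with $|u|\le\ell$, the positive and the negative placements on $u$ have the same mass. We call this mass $a(u)$.

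The initial family is balanced at all lengths. Indeed, placements with index $|u|$ cancel in $L$-pairs. For nonblank $u$, the other placements of a quadruple count the occurrences of $u$ in the padded $LR$, minus those in the padded $L$ and $R$. These counts sum to zero because $\partial(x-y^*)=0$. The blank word is then balanced because the total signed mass is zero.

An \emph{$L$-cycle of level $t$} is a cyclic sequence of distinct $L$-pairs with \emph{offsets} in $[0,2^t)$ and the following two properties. Write each atom along $\mathbb Z$ with its mark just after its offset. First, the positive atom of each pair agrees on $(-2^t,2^t]$ with the negative atom of the next pair. Second, some pair of offset $0$ has a nonempty left side. To \emph{trim} the cycle is to replace by blanks all letters of its atoms at coordinates $\le0$. We define $R$-cycles and their trimming by mirror symmetry. Trimming preserves both pairings.

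Put $c=\lceil\sqrt T\rceil$, and let $\cA_{2T+1}$ be the initial family. For $t=2T,\dots,0$, obtain $\cA_t$ from $\cA_{t+1}$ by trimming cycles of level $t$ with at most $c$ pairs, as long as any exist.

Charge the mass of each atom to the levels $\lfloor\log_2|L|\rfloor$ and $\lfloor\log_2|R|\rfloor$ of its initial nonempty sides. Whenever it is trimmed at level $t$ with offset $j$, charge its mass to level $t$ and, if $j>0$, to level $\lfloor\log_2j\rfloor$. Let $M_t$ be $k/c$ plus the charge to level $t$, and let $M_I=\sum_{t\in I^+}M_t$. Errors of order $\eta T^2k$ are $O(M_t)$, and we absorb them without comment.

\begin{lemma}\label{trim}
The family $\cA_t$ is balanced up to $2^t$, and $\sum_tM_t=O(k\sqrt T)$.
\end{lemma}

\begin{proof}
Trimming an $L$-cycle affects only placements whose window contains the coordinate $0$. Fix such a window, of length at most $2^t$. The words read there by all atoms of the cycle cancel, both before and after trimming. An atom has no placement in the window only if its offset lies to the right of it, and such atoms cancel within their pairs. So balance is preserved. For $R$-cycles, note that the indices $0$ and $|u|$ each cancel in pairs, so the notion of balance is invariant under mirror images.

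Each trimming empties the common side of some pair. Hence there are $O(Nk)$ trimmings, and each charges $O(c/N)$. The sum of the $M_t$ is $O(ck+kT/c)$.
\end{proof}

The \emph{type} of a pair consists of the sides of its two atoms. The number of possible types does not depend on $N$. Call a type \emph{rare} in $\cA_t$ if fewer than $c$ pairs have it. We take $N$ so large that pairs of rare types always have total mass at most $\eta k$.

\medskip\noindent\textbf{Flows.}
Fix $\cA_t$, a word $p$, and a length $\ell$ with $|p|+\ell\le2^t$. For $|q|=\ell$, let $\alpha_q^\pm$ be the masses of the positive and negative placements on $pq$ with index at most $|p|$. Let $\beta_q^\pm$ be those with a larger index. Then
\[
\sum_q\alpha_q^\pm=a(p),\qquad a(pq)=\alpha_q^++\beta_q^+=\alpha_q^-+\beta_q^-.
\]
At an index above $|p|$, the two atoms of an $L$-pair read words with the same prefix of length $|p|$. If that prefix is $p$, draw an arc of mass $1/N$ from the extension $q$ of the negative atom to that of the positive atom. Thus $q$ has inflow $\beta_q^+$ and outflow $\beta_q^-$. Remove simple directed cycles, including loops, until none is left. Let $\kappa(p)$ be the number removed, divided by $N$.

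\begin{lemma}\label{flow}
(I) Let $F=\sum_q\max(\beta_q^--\beta_q^+,0)$. Then $\beta_q^\pm\le F+\kappa(p)$ for all $q$. For each sign, the extensions can be ordered so that
\[
a(pq)\le\sum_{q'\le q}\alpha_{q'}^\pm+\kappa(p).
\]
(II) If $\ell=2^s$, $s\ge g$ and $\ell\le i\le2^t-\ell$, then
\[
\sum_{|p|=i,\ p\text{ nonblank}}\kappa(p)=O\Bigl(\ell\sum_{j=s-g}^tM_j\Bigr).
\]
Both statements also hold for extensions to the left, using $R$-pairs.
\end{lemma}

\begin{proof}
(I) Order the remaining graph topologically. An arc entering $q$ leaves the set $\{q'<q\}$, and no arc enters this set. So the remaining inflow of $q$ is at most
\[
\sum_{q'<q}(\beta_{q'}^--\beta_{q'}^+)=\sum_{q'<q}(\alpha_{q'}^+-\alpha_{q'}^-).
\]
The removed cycles add at most $\kappa(p)$. This proves the claims for the positive sign. Reverse the order for the negative sign.

(II) Call an arc \emph{exceptional} if its index is among the last $\eta\ell$, or an atom of its pair is trimmed at a level in $[s-g,t)$, or its pair has a rare type in $\cA_{s-g}$. The mass of the exceptional arcs obeys the stated bound. All arcs together have mass $O(k\ell)$, so cycles with more than $c$ arcs contribute $O(k\ell/c)$.

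Suppose that a removed cycle has at most $c$ arcs and none is exceptional. Subtract its smallest index from all its indices to obtain offsets. Drop the pairs with offset at least $\eta\ell$; their two atoms agree on $(-\eta\ell,\eta\ell]$. Replace repeated pairs by distinct pairs of the same type. A pair of offset $0$ has a nonempty left side, since $p$ is nonblank. We have found an $L$-cycle of level $s-g$ with at most $c$ pairs in $\cA_{s-g}$, a contradiction.
\end{proof}

\noindent\textbf{Bundles.}
Give each atom random nested windows of lengths $1,2,4,\dots$. The first is the letter just before its mark. Each window extends the preceding one to the left or to the right with equal probability, so the index in each window is uniform. We write $\int$ for the expectation over these windows, summed over atoms according to mass.

The \emph{bundle} of an atom at level $t$ is the set of placements with its sign on the word that it reads in its window of length $2^t$. We record a placement by its atom and by its index relative to that of the given atom. Thus bundles of different levels can be intersected. Let $S_t$ be the bundle of level $t$ in $\cA_t$, and $S'_t$ the one in $\cA_{t+1}$. Write $|S|$ for the mass of $S$. Put
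\[
\Gamma(\xi)=1+\ln(1+\xi),\quad \phi=\ln\Gamma,\quad
d(S,S')=\phi(|S|)+\phi(|S'|)-2\phi(|S\cap S'|).
\]
The function $\phi$ is increasing and concave, $\phi(0)=0$, and $\xi\phi'(\xi)\le1$. It is $O(g)$ on all masses that occur. Let $d_t=d(S_t,S'_t)+d(S'_t,S_{t+1})$, except that $d_t=0$ if the window of level $t$ is blank in $\cA_t$. A nonvoid atom has a blank window of level $t$ with probability at most $2^{-t}$.

\begin{lemma}\label{drift}
$\sum_{t=g}^{2T}\int d_t=\tO(k\sqrt T)$.
\end{lemma}

\begin{proof}
Let $\ell=2^t$. Let $\Theta_t$ and $\Theta'_t$ be the values of $\frac2\ell\sum_ua(u)\phi(a(u))$ in $\cA_t$ and $\cA_{t+1}$, where $u$ ranges over nonblank words of length $\ell$. They lie in $[0,O(gk)]$ and differ by $O(gM_t)$.

First consider the change of family. On a given word and for a given sign, let the atoms not trimmed at level $t$ have placements of mass $\alpha$. Let the others have masses $\mu,\mu'$ in the two families. The former contribute at most
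\[
\alpha\bigl(\phi(\alpha+\mu)+\phi(\alpha+\mu')-2\phi(\alpha)\bigr)\le\mu+\mu',
\]
and the latter $O(g)$ per unit of mass. After division by $\ell$, the term $d(S_t,S'_t)$ contributes $O(gM_t)$.

Next consider, in $\cA_{t+1}$, the extensions of a nonblank $p$ of length $\ell$, in one direction and for one sign. Write $a=a(p)$, and use the order of Lemma~\ref{flow} to put
\[
\sigma_q=\sum_{q'\le q}\alpha_{q'},\qquad b_q=\min(a(pq),\sigma_q),\qquad
G=\sum_q\alpha_q\bigl(\phi(a)-\phi(b_q)\bigr).
\]
Then $\alpha_q\le b_q\le a$. By Lemma~\ref{flow} and concavity,
\begin{equation}\label{over}
\sum_q\alpha_q\bigl(\phi(a(pq))-\phi(b_q)\bigr)\le\kappa(p)\sum_q\alpha_q\phi'(\sigma_q)\le\kappa(p)\phi(a),
\end{equation}
and also
\begin{equation}\label{split}
G\ge\phi'(a)\sum_q\alpha_q(a-\sigma_q)=\tfrac12\phi'(a)\sum_q\alpha_q(a-\alpha_q).
\end{equation}
Let $G_t$ be the sum of $G$ over all such $p$, signs and directions, divided by $2\ell$. Placements in a blank half of a nonblank word have normalized mass $O(\eta k)$. So~\eqref{over} and Lemma~\ref{flow}(II) give
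\[
G_t\le\Theta'_t-\Theta_{t+1}+O\Bigl(g\sum_{j=t-g}^{t+1}M_j\Bigr).
\]
This telescopes to $\sum_tG_t=\tO(k\sqrt T)$.

We claim that if $\alpha\le b\le\min(a,\alpha/\eta)$, then
\begin{equation}\label{point}
\phi(b)-\phi(\alpha)=O(g^2)\bigl(\phi'(a)(a-\alpha)+\phi(a)-\phi(b)\bigr).
\end{equation}
We have $\Gamma(b)-\Gamma(\alpha)\le g$. If $\Gamma(a)\ge2\Gamma(b)$, the left side is at most $g$, while $\phi(a)-\phi(b)\ge\ln2$. Otherwise $\Gamma(a)=O(g)\Gamma(\alpha)$. The inequality $\ln\xi\le(1+\ln\xi)(1-1/\xi)$ for $\xi=(1+b)/(1+\alpha)$ then gives
\[
\phi(b)-\phi(\alpha)\le\frac{\ln\xi}{\Gamma(\alpha)}
\le\frac{O(g^2)}{\Gamma(a)}\cdot\frac{a-\alpha}{1+a}=O(g^2)\phi'(a)(a-\alpha).
\]

Finally, for a placement counted by $\alpha_q$,
\[
d(S'_t,S_{t+1})=\bigl(\phi(a)-\phi(b_q)\bigr)+2\bigl(\phi(b_q)-\phi(\alpha_q)\bigr)+\bigl(\phi(a(pq))-\phi(b_q)\bigr).
\]
Placements with $\alpha_q<\eta a(pq)$ have normalized mass $O(\eta k)$. For the others, \eqref{over}--\eqref{point} bound the sum by $O(g^2)G+O(g)\kappa(p)$. Summing proves the lemma.
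\end{proof}

Now fix a node $I$. Write $I^+=[t_-,t_+]$, and work in $\cA_{t_+}$ unless stated otherwise. Let $\mu^\pm(\omega)$ be the masses of the positive and negative nonvoid atoms with padded cell $\omega$. Put
\[
\Psi=\sum_{\omega,\pm}\psi(\mu^\pm(\omega)),\qquad
\Phi(\ell)=\frac2\ell\sum_{\substack{|u|=\ell\\u\text{ nonblank}}}\psi(a(u)),\qquad
K_I=M_I+\sum_{t\in I^+}\int d_t .
\]
By Lemmas~\ref{trim} and~\ref{drift}, $\sum_IK_I=\tO(k\sqrt T)$. The next lemma says that a bundle is essentially contained in one padded cell.

\begin{lemma}\label{bundle}
For every $j\in I^+$, we have $\E\Psi-\Phi(2^j)\le\tO(K_I)$.
\end{lemma}

\begin{proof}
Let $\chi(\xi)=1/(1+\xi)$. Then $\Psi$ is the integral over nonvoid atoms of $\chi(\mu)$, where $\mu$ is the mass with the same sign and padded cell. Up to $O(M_I)$ for the change of family, $\Phi(2^j)$ is the integral of $\chi(|S_j|)$ over the same atoms. As $0\le\chi\le1$, we may discard sets of mass $O(M_I)$.

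Let $U$ be the word in the window of level $t_+$. Discard the atoms trimmed at a level in $I^+$. Also discard the cases where the window of level $t_-$ is blank, or the mark is within $5m$ of an end of $U$.

We next discard the cases where $U$ has a period at most $2^{t_-}=\eta^2r$. Let $Z_t$ be $2^{-t}$ times the mass of the placements on nonblank words of length $2^t$ with such a period. If $2^t\ge r$, a word of this kind of length $2^{t+1}$ is determined by its first half. So Lemma~\ref{flow} gives $Z_{t+1}\le Z_t/2+O(M_I)$. At least $g$ levels lie between $\log_2r$ and $t_+$, and hence $Z_{t_+}=O(M_I)$.

Let $\mu_0$ be the mass of the placements in $S_{t_+}$ whose index lies in the window of level $t_-$. As $U$ has no short period, they belong to distinct atoms. By Lemma~\ref{select}, each has the same padded cell as our atom with probability $1-O(\eta T)$. Thus $\E\chi(\mu)\le\chi(\mu_0)+O(\eta T)$. With $d=\sum_{t\in I^+}d_t$, it now suffices to prove
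\begin{equation}\label{goal}
\chi(\mu_0)-\chi(|S_j|)\le O(gd+\eta)
\end{equation}
outside a set of mass $O(\eta k)$.

We may assume $d\le1/(100g)$. Consider the sequence $S_{t_-},S'_{t_-},\dots,S_{t_+}$, with the intersection of each two neighbors inserted between them. Along it, $\phi$ has total variation at most $d$. So all values of $\Gamma$ are within a factor 2 of $\Gamma_*=\Gamma(|S_{t_+}|)$, and their total variation is at most $2\Gamma_*d$.

Suppose first that $\Gamma_*\le10g$. The variation of $\Gamma$ is at most $1/5$, so all numbers $1+|S|$ are within a factor 2 of each other. The successive symmetric differences therefore have total mass $O(gd)(1+|S_j|)$. The intersection of the whole sequence is counted in $\mu_0$. Hence $|S_j|-\mu_0\le O(gd)(1+|S_j|)$, which gives~\eqref{goal}.

Suppose now that $\Gamma_*>10g$, so that all masses in the sequence exceed 1. Put
\[
\Pi=\prod_{t=t_-}^{t_+-1}\frac{|S'_t\cap S_{t+1}|}{|S_{t+1}|}.
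\]
Then $\ln(1/\Pi)$ is at most twice the variation of $\Gamma$, so $\Pi\ge e^{-\Gamma_*/25}$. Each factor is the fraction of the mass on a dyadic subword of $U$ that lies in a specified half. For fixed $U$ and sign, these products over the dyadic subwindows of level $t_-$ thus sum to at most 1. It follows that the cases with $\mu_0<\eta\Pi|S_{t_+}|$ have total mass $O(\eta k)$. In the other cases $\mu_0\ge\eta e^{\Gamma_*-2-\Gamma_*/25}\ge1/\eta$, and~\eqref{goal} holds.
\end{proof}

We now return from the trimmed atoms to the equations.

\begin{lemma}\label{transfer}
$\E\sum_{\text{cells }\omega}|\mu^+(\omega)-\mu^-(\omega)-\Delta_I(\omega)|=O(M_I)$.
\end{lemma}

\begin{proof}
For the initial family the sum is zero. Consider one trimming at a level $t\ge t_+$. Call a pair of the cycle \emph{near} if its offset is at most $\eta^2r$, \emph{far} if it is at least $6m$, and \emph{middle} otherwise. Middle pairs are charged to $I^+$. Far pairs keep their padded cells, and their two atoms agree on $(-6m,6m]$. Near atoms have no cell after the trimming.

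Before the trimming, the positive atom of a near pair agrees on $(-6m,6m]$ with the negative atom of the next pair that is not far. If this pair is near, the two atoms have the same padded cell with probability $1-O(\eta T)$, and then they cancel. At most two near atoms per middle pair are left unmatched. Summing over all trimmings gives $O(M_I+\eta Tck)$.
\end{proof}

\begin{lemma}\label{feasible}
For $r\le\ell\le2m$,
\[
\frac1\ell\sum_{|u|=\ell}\Bigl|\sum_{(\omega,i)\text{ on }u}D_I(\omega)-\occ_uz_0\Bigr|=O(M_I).
\]
Moreover $\E\viol(D)=O(\sum_IM_I)$. Both statements also hold for $D^*$.
\end{lemma}

\begin{proof}
Call a cut \emph{small} if $\min(|L|,|R|)\le\eta^2r$, and \emph{large} if this minimum is at least $5m$. The other cuts have weight at most $M_I$. A small cut has no cell and straddles at most $\eta^2r$ substrings of length $\ell$. A large cut has a cell at distance at most $2\eta r$. Since $\partial x=z_0$, the first statement follows, and it covers (E1).

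For (E2), a cut that is large for $J$ satisfies $\cell_I\cell_J\lambda=\cell_I\lambda$ with probability $1-O(\eta T)$. A cut that is small for $J$ has neither cell. The expected violation is $O(M_J)$. Equation (E3) holds exactly.

For (E4), let $\nu_p[v]$ count the occurrences of $p$ in $v$ that end between $1$ and $r$ letters before the end of $v$. Then $\sum_wD_I(p,w)=-\nu_p(\partial\cell_Ix)$. If any cell exists, then $2m\le n$, and so $\nu_p(\partial x)=\nu_p(z_0)=0$. For fixed $|p|$, replacing a small or large cut by its image under $\cell_I$ changes the vector $(\nu_p)_p$ of its boundary by $O(\eta r)$. For any other cut the change is $O(r)$. There are $m/r$ lengths, each with weight $1/m$, so the violation is $O(M_I)$. The proof for $y^*$ is identical.
\end{proof}

\begin{theorem}\label{structure}
Let $V$ be $\viol(D)+\viol(D^*)$ plus the weighted sum of the defects of all equations. Then $\E V=\tO(k\sqrt T)$.
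\end{theorem}

\begin{proof}
Lemma~\ref{feasible} bounds the violations. For the defects, fix $I$ and a power of two $\ell\in[r,2m]$. Replacing a nonvoid atom by its padded cell shifts its indices by at most $2\eta r$. In any interval of indices, this changes only $O(\eta r)$ of the words on which it is placed.

On a word $u$ of length $\ell$, form the list with entries $\mu^+(\omega)$ and $-\mu^-(\omega)$ for each placement of a padded cell $\omega$ on $u$. The defects of these lists sum to $\ell(\Psi-\Phi(\ell))+O(\eta rk)$. In particular,
\begin{equation}\label{upper}
\Phi(\ell)\le\Psi+O(\eta k).
\end{equation}
Merge the two entries of each placement, and delete the padded cells with blanks. Lemmas~\ref{defect}(I), \ref{bundle} and~\ref{transfer} give
\begin{equation}\label{words}
\frac1\ell\,\E\sum_{|u|=\ell}\df\bigl(\Delta_I(\omega):(\omega,i)\text{ on }u\bigr)=\tO(K_I).
\end{equation}
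By Lemma~\ref{feasible}, the absolute values of the sums of these lists total $O(\ell M_I)$.

\emph{Equations (E1)--(E3).} The bound~\eqref{words} covers (E1). For (E3), take $\ell=r$, fix $|p|$, and group the placements on $w$ by the preceding word $p$. The closed groups are the equations (E3), so Lemma~\ref{defect}(II) applies.

For (E2), use~\eqref{words} at the parent $J$, with $\ell=2^s$ for a level $s\in I$. Group the placements $(\omega',i)$ on a word by the cell $\cell_I(\omega')$ and the index of its midpoint. A group whose index is more than $2\eta r_I$ from both ends is the complete left side of an equation (E2). Every nonempty left side arises at least $\ell/2$ times. Closing it gives the list of the equation, up to the violations by $D$ and $D^*$. Lemma~\ref{defect} bounds the expected defects by $\tO(K_J)$.

\emph{Equation (E4).} Fix an allowed length $|p|$. Use the flow notation for the extensions $w$ of $p$ by $r$ letters, and put $Q(p,w)=\beta_w^+-\beta_w^-$. Let $b_w=\max(\beta_w^+,\beta_w^-)$ and $\gamma_w=\min(\alpha_w^+,\alpha_w^-)$. Then
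\[
a(pw)=b_w+\gamma_w,\qquad a(p)=F+\sum_w\gamma_w.
\]
Since $b_w\le F+\kappa$ with $\kappa=\kappa(p)$, concavity gives
\[
\sum_w\bigl(\psi(a(pw))-\psi(b_w)\bigr)\ge\psi(a(p)+\kappa)-\psi(F+\kappa)\ge\psi(a(p))-\psi(F)-\kappa .
\]
By the definition of the defect,
\[
2\psi(b_w)=\psi(\beta_w^+)+\psi(\beta_w^-)+\psi(|Q(p,w)|)-\df(\beta_w^+,-\beta_w^-,-Q(p,w)).
\]
Also $\df(Q(p,\cdot))=\sum_w\psi(|Q(p,w)|)-2\psi(F)$. Together these yield
\begin{align}
2\sum_w\psi(a(pw))-2\psi(a(p))\ge{}&\df(Q(p,\cdot))+\sum_{w,\pm}\psi(\beta_w^\pm)\notag\\
&-\sum_w\df(\beta_w^+,-\beta_w^-,-Q(p,w))-2\kappa(p).\label{gain}
\end{align}
For the blank $p$ we use instead the trivial lower bound $\sum_{w,\pm}\psi(\beta_w^\pm)-2$. Blank words contribute $O(1)$ to the sums below, and this is $O(rM_I)$.

For fixed $w$, the numbers $\beta_w^+,-\beta_w^-$, as $p$ varies, form a list with positive and negative totals $a(w)$. Let $Z$ be the sum of the defects of these lists. Then
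\[
\sum_{p,w,\pm}\psi(\beta_w^\pm)=r\Phi(r)+Z+O(1).
\]
Replacing atoms by padded cells and using subadditivity bounds the same sum by $r\Psi+O(rM_I)$. So $Z\le r(\Psi-\Phi(r))+O(rM_I)$. By Lemma~\ref{defect}(II), the three-term defects in~\eqref{gain} sum over all $p,w$ to at most $3Z$. By Lemma~\ref{flow}(II), the left sides of~\eqref{gain} therefore sum to at least
\[
\sum_{p\text{ nonblank}}\df(Q(p,\cdot))+r\Psi-3r(\Psi-\Phi(r))-O(rM_I).
\]
Now sum over the $m/r$ lengths. The left sides telescope to $2m\Phi(2m)-m\Phi(m)+O(1)$. Applying~\eqref{upper} with $\ell=2m$, we obtain
\[
\frac1m\sum_{p\text{ nonblank}}\df(Q(p,\cdot))\le(\Psi-\Phi(m))+3(\Psi-\Phi(r))+O(M_I).
\]
By Lemma~\ref{bundle} this has expectation $\tO(K_I)$.

Delete the entries where $pw$ contains a blank; this does not increase the defects. On the remaining entries, $\frac1m\E\sum|Q(p,w)-\Delta_I(p,w)|=O(M_I)$. For atoms with a cell, this follows from the shift of indices and Lemma~\ref{transfer}. An atom without a cell has a side shorter than $5m$, whose length is an initial length or an offset. Either it is charged to $I^+$, or this side has length at most $\eta^2r$. In the latter case it has at most $\eta^2r+1$ placements on words of a given length without blanks. So the defects of (E4) have expected weight $\tO(K_I)$.

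Summing over all nodes completes the proof.
\end{proof}

\section{A Sublogarithmic Approximation Algorithm}

It remains to round $D$ without knowing $D^*$. Choose $\theta$ uniformly from $[1/5,2/5]$. A variable is \emph{ambiguous} if its value under $D$ is at distance more than $\theta$ from the integers. Round each other variable to the nearest integer. For each ambiguous variable, one bit chooses the floor or the ceiling. Every such assignment $Y$ satisfies $|Y|\le5|D|$.

\begin{lemma}\label{round}
The bits can be chosen in randomized polynomial time so that, for fixed cells,
$\E\viol(Y)=O(V+\sqrt{VkT}+1)$.
\end{lemma}

\begin{proof}
Let $\gamma(\xi)=\operatorname{sign}(\xi)\lfloor|\xi|+\theta\rfloor$ and $Y^\circ=D^*+\gamma(\Delta)$. Almost surely $Y^\circ$ is one of the allowed assignments: it rounds each ambiguous variable towards $D^*$. We have $\E|\gamma(\xi)-\gamma(\xi')|\le5|\xi-\xi'|$.

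Let $v_1\ge v_2\ge\cdots$ be the positive terms of an equation under $\Delta$, with sum $P$. If $P<1/5$, none is ambiguous, and $\gamma(v_i)=\gamma(P)=0$. Otherwise~\eqref{defformula} shows that $S=\sum_{i\ge2}\min(v_i,1)$ is at most 24 times the defect, since $v_i\le P/2$ for $i\ge2$. The fractional parts of $v_2,v_3,\dots$ sum to at most $S$. Hence $\E|\sum_i\gamma(v_i)-\gamma(P)|\le10S$, and the expected number of ambiguous terms among $v_2,v_3,\dots$ is at most $5S$.

The same holds for the negative terms. The positive and negative totals differ by at most the errors of $D$ and $D^*$ in the equation. It follows that $\E\viol(Y^\circ)=O(V)$. It also follows that the weighted number of ambiguous terms in equations with at least three of them has expectation $O(V)$. These equations therefore contribute $O(V)$ in expectation for any choice of bits. Equations with no ambiguous term have the same error as under $Y^\circ$.

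The error of any remaining equation is $|b+\xi_1|$ or $|b+\xi_1+\xi_2|$, where $b$ is an integer and each $\xi_i$ is a bit or its complement. With two terms and $b=-1$, this is the indicator of $\xi_1=\xi_2$. In all other cases it is a nonnegative constant plus indicators of conditions on single bits. Apart from these constants, which $Y^\circ$ pays too, we have an instance of Theorem~\ref{gw}. Each ambiguous term has absolute value at least $1/5$ under $D$, so the total weight is $O(kT)$ by~\eqref{mass}. The optimum is at most $\viol(Y^\circ)$. Theorem~\ref{gw} and Jensen's inequality finish the proof.
\end{proof}

Algorithm 1 collects the steps.

\begin{algorithm}[tb]
\caption{The approximation algorithm for MCSP}
\textbf{Input:} Two related chromosomes $A$ and $B$.\\
\textbf{Output:} A common partition of $A$ and $B$.
\begin{algorithmic}[1]
\STATE Add the strings $X,X'$ and solve the linear program for $x$.
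\STATE Sample the maps $\cell_I$. Compute $D$ and the equations (E1)--(E4).
\STATE Sample $\theta$ and round $D$ to an integer assignment $Y$ (Lemma~\ref{round}).
\STATE Turn $Y$ into a solution for $z_0$ (Theorem~\ref{realize}).
\STATE Extract a common partition (Lemma~\ref{equiv}), delete $X,X'$, and return it.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{main}
Algorithm 1 runs in polynomial time. The expected number of blocks in its output is at most $(\log n)^{3/4}(\log\log n)^{O(1)}$ times the optimum.
\end{theorem}

\begin{proof}
By Theorem~\ref{structure}, Lemma~\ref{round} and Jensen's inequality,
\[
\E\viol(Y)=\tO\Bigl(k\sqrt T+\sqrt{k\sqrt T\cdot kT}\Bigr)=\tO(kT^{3/4}).
\]
Theorem~\ref{realize} and Lemma~\ref{equiv} give the same bound for the number of blocks.

The tree has $O(T)$ nodes, and each has polynomially many variables and equations. The random orders need only be sampled on the polynomially many words that are inspected. All integer coefficients and string lengths are polynomially bounded. So every step takes polynomial time.
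\end{proof}

Taking the best of several runs gives twice this ratio with exponentially small failure probability. The applications use the standard reductions~\cite{Chen,KW,SS}, which we recall.

\begin{corollary}
Each of the following has a randomized polynomial time approximation with ratio $(\log n)^{3/4}(\log\log n)^{O(1)}$, which also outputs the operations: the reversal distance of signed or unsigned strings, the transposition distance, the block-interchange distance, and the edit distance with moves.
\end{corollary}

\begin{proof}
Assume that the distance $d$ is positive. Each operation cuts the string in $O(1)$ places. So $d$ signed reversals, transpositions or block interchanges give a common partition with $O(d)$ blocks. For the last two operations we make all signs positive. Conversely, $K$ blocks can be put in place one at a time with $O(K)$ operations.

For unsigned reversals, replace each letter $a$ by $(+a)(-a)$. The new strings have a common partition with $O(d)$ blocks. Given one with $K$ blocks, remove from each block a leading negative letter and a trailing positive letter, if present. The remaining blocks consist of whole original letters and still match up to reversal. Match the $O(K)$ uncovered original letters individually.

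In the edit distance with moves, one may insert, delete or replace a letter, or move a substring. Append to each string the letters that it lacks relative to the other. At most $2d$ letters are appended. An optimal script splits the original strings into $O(d)$ common blocks and $O(d)$ single letters. Hence the new strings have a common partition with $O(d)$ blocks. A common partition with $K$ blocks gives a script of length at most $K+2d$.
\end{proof}

\section{Concluding Remarks}

We have shown that the correspondence between repeated genes can be chosen within a sublogarithmic factor of the optimum. The result is asymptotic, and we have not tried to make the algorithm practical. The exponent $3/4$ comes from two square roots: the balance between short and long cycles in Lemma~\ref{trim}, and the rounding in Theorem~\ref{gw}. Improving the bound of Theorem~\ref{structure} to $\tO(k)$ would give the exponent $1/2$ with the same algorithm. It would also be interesting to derandomize the algorithm, and to extend it to the symmetric reversals of~\cite{Tong}.

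\end{document}
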